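\documentclass[11pt,british]{article}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{myassumption}{Assumption}
\renewcommand{\themyassumption}{A}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\gb}[1]{\langle#1\rangle}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
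\DeclareMathOperator{\av}{av}

\title{Polynomial time posterior sampling in spiked Wigner models down to the recovery threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider sampling from the posterior distribution in the rank-one spiked Wigner model at a constant signal-to-noise ratio $\lambda$. For $\mathbb{Z}_2$ synchronisation we give an algorithm with vanishing total variation error and cost $n^{3+o(1)}$ for every $\lambda\neq1$. Above the recovery threshold $\lambda=1$, such a guarantee was previously available only for sufficiently large $\lambda$. The result extends to every finitely supported prior satisfying a scalar condition that rules out first-order phase transitions. It also covers the Sherrington--Kirkpatrick model at all inverse temperatures below one. The proof applies the local curvature and convexification strategy of Nickl and Wang and of Altmeyer to the TAP free energy, in place of the log-likelihood.
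\end{abstract}

\section{Introduction}

Recovering a low-rank signal from a noisy matrix is a basic task in principal component analysis, community detection and synchronisation. At the noise levels of most interest a positive fraction of the signal remains uncertain. The posterior distribution describes this uncertainty, but it is of limited use unless it can be sampled. The benchmark for such questions is the spiked Wigner model. A signal $x\in\R^n$ has independent coordinates with law $\pi$, and one observes the symmetric matrix $Y$ with zero diagonal and
\begin{equation}\label{eq:model}
Y_{ij}=\frac{\lambda}{n}x_ix_j+W_{ij},\qquad i<j,
\end{equation}
where the $W_{ij}\sim N(0,1/n)$ are independent of each other and of $x$. The posterior is
\begin{equation}\label{eq:posterior}
\Pi(\sigma|Y)\propto f_Y(\sigma)=\prod_{i=1}^n\pi(\sigma_i)\,\exp\Big(\sum_{i<j}\Big(\lambda Y_{ij}\sigma_i\sigma_j-\frac{\lambda^2}{2n}\sigma_i^2\sigma_j^2\Big)\Big).
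\end{equation}
For $\pi$ uniform on $\{-1,1\}$ this is $\mathbb{Z}_2$ synchronisation. Non-trivial estimation is then possible exactly when $\lambda>1$, and approximate message passing (AMP) attains the Bayes risk throughout this range \cite{DAM,LM,MV}.

Much less is known about sampling. Montanari and Wu \cite{MW} analyse a diffusion based sampler for large $\lambda$. Their guarantee is in a normalised Wasserstein distance, which tolerates $o(n)$ wrong coordinates and therefore does not control posterior probabilities of general events. Recently, Paliy and Sohn \cite{PS} obtained total variation guarantees for $\mathbb{Z}_2$ synchronisation, using Glauber dynamics with a spectral initialisation, again for sufficiently large $\lambda$. To our knowledge it has remained open whether the posterior can be sampled in total variation and in polynomial time for all $\lambda>1$.

Our starting point is a strategy from Bayesian inverse problems, introduced by Nickl and Wang \cite{NW} and developed for general likelihoods by Altmeyer \cite{Alt}. It has three ingredients: curvature on a small ball, derived from the Fisher information; contraction of the posterior to that ball; and an initialiser which locates it. A penalty acting only away from the centre of the ball then yields a globally convex surrogate problem with essentially the same solution. This cannot be applied to \eqref{eq:posterior} as it stands, because the parameter is discrete and the posterior does not contract around $x$. We apply it instead to the vector of posterior \emph{marginals}, with the free energy of Thouless, Anderson and Palmer (TAP) \cite{TAP} playing the role of the negative log-likelihood.

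In this work we solve the sampling problem for $\mathbb{Z}_2$ synchronisation at every $\lambda\neq1$ (Corollary~\ref{cor:Z2}), as a consequence of a result for general finitely supported priors (Theorem~\ref{thm:main}). The algorithm draws one coordinate at a time, and computes each conditional law by minimising a convexified TAP free energy. Since there are $n$ steps, these laws have to be correct to order $n^{-1/2}$ on average. This is far beyond the $o(1)$ accuracy provided by state evolution for AMP. The main observation is that, after summing over the steps, the true conditional marginals solve the TAP equations with precisely this accuracy, for every prior and every $\lambda$ (Proposition~\ref{prop:TAP}). No rate for the concentration of overlaps is needed. Convexity of the surrogate turns this small residual into a small error. The resulting proposal is then close enough to the posterior to be corrected by importance resampling.

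Several of our tools come from earlier work. Sequential sampling with approximate marginals is known as belief propagation guided decimation \cite{MRS}, and its range of validity was studied with methods from statistical physics in \cite{GDKZ}. Proposition~\ref{prop:TAP} combines a cavity computation (cf.\ \cite{Tal}) with the pinning lemma of \cite{Mon,RT}. Local convexity of the TAP free energy was proved for $\mathbb{Z}_2$ synchronisation by Celentano, Fan and Mei \cite{CFM}, and for linear models in \cite{CFLM}. We need it for general priors and with revealed coordinates, and we prove this by Celentano's method of Gaussian comparison conditionally on AMP iterates \cite{Cel}. TAP based samplers for spin glasses originate in \cite{EMS}. They were made accurate in total variation for spherical models in \cite{HMP}, and for the Sherrington--Kirkpatrick model at $\beta<1/2$ in \cite{DLSS}, where a final reweighting step also appears.

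Our result has limitations. The critical value $\lambda=1$ is excluded, the error tends to zero slowly, and we prove nothing about the mixing of Glauber dynamics. For large $\lambda$ the algorithm of \cite{PS} is faster than ours.

Section~\ref{sec:general} constructs the surrogate and the sampler and proves the general guarantee. Section~\ref{sec:appl} treats concrete models. The proofs of three supporting propositions are collected in Section~\ref{sec:proofs}.

Constants $C$ depend only on $\pi$ and $\lambda$ unless stated otherwise, and may change between lines. We write $\norm{\cdot}$ for Euclidean norms, $\norm{\cdot}_{\op}$ and $\norm{\cdot}_{\mathrm F}$ for the operator and Frobenius norms, and $\osc d=\max d-\min d$. Relative entropy is denoted by $\KL$. Pinsker's inequality is used in the form $\norm{p-q}^2\le\norm{p-q}_1^2\le2\KL(p|q)$. Costs are counted in real arithmetic, with unit cost for elementary functions and uniform random numbers, and cost $O(n^3)$ for an eigendecomposition.

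\section{General sampling guarantees}\label{sec:general}

Let $\lambda>0$ be fixed and known. The prior $\pi$ has finite support $\A\subset[-B,B]$ with at least two points, and $\sum_aa^2\pi(a)=1$. Let $\P$ be the joint law of $(x,Y)$, and let $\Delta\subset\R^{\A}$ be the simplex of probability vectors. Put
\[
e=(\delta_{x_1},\dots,\delta_{x_n})\in\Delta^n,\qquad \F_k=\sigma(Y,x_1,\dots,x_k),\qquad p^k=\E[e|\F_k].
\]
Thus $p^k_i$ is the posterior law of $x_i$ once the first $k$ coordinates are revealed, and
\begin{equation}\label{eq:chain}
\Pi(x|Y)=\prod_{k=0}^{n-1}p^k_{k+1}(x_{k+1}).
\end{equation}
The vector $p^k$ lies in $\Delta_k=\{\nu\in\Delta^n:\nu_i=\delta_{x_i}\text{ for }i\le k\}$.

\subsection{The TAP free energy}

For $\nu\in\Delta^n$ let $m_i=\sum_aa\nu_i(a)$, $Q=\norm{m}^2/n$ and $S=n^{-1}\sum_{i,a}a^2\nu_i(a)$. The TAP free energy is
\[
F(\nu)=\sum_{i=1}^n\KL(\nu_i|\pi)+U(\nu),\qquad U(\nu)=-\frac\lambda2m^\top Ym+\frac{\lambda^2n}{4}\big(2SQ-Q^2\big).
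\]
For $\gamma\ge0$ and $h\in\R$ let $\pi_{\gamma,h}(a)\propto\pi(a)e^{ha-\gamma a^2/2}$. The stationary points of $F$ on $\Delta_k$ are the fixed points of the map $T_k:\Delta_k\to\Delta_k$ given for $i>k$ by $T_k(\nu)_i(a)\propto\pi(a)\exp(-\partial U(\nu)/\partial\nu_i(a))$. Explicitly,
\begin{equation}\label{eq:T}
T_k(\nu)_i=\pi_{\lambda^2Q,\,h_i},\qquad h_i=\lambda(Ym)_i-\lambda^2(S-Q)m_i.
\end{equation}

For a direction $\delta\in(\R^{\A})^n$ put $v_i=\sum_aa\delta_i(a)$ and $w_i=\sum_aa^2\delta_i(a)$. Then
\begin{equation}\label{eq:hess}
\nabla^2U(\nu)[\delta,\delta]=-\lambda v^\top Yv+\lambda^2\Big((S-Q)\norm v^2+\frac2n(m^\top v)\sum_iw_i-\frac2n(m^\top v)^2\Big).
\end{equation}
Hence there is a constant $L$ with $\norm{\nabla^2U}_{\op}\le L$ on $\Delta^n$ whenever $\norm Y_{\op}\le\lambda B^2+3$. The latter event has probability tending to one. Call $\delta$ \emph{tangent} at $\nu$ if every $\delta_i$ sums to zero and vanishes where $\nu_i$ does. For such $\delta$,
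\[
\nabla^2F(\nu)[\delta,\delta]=I_\nu(\delta)+\nabla^2U(\nu)[\delta,\delta],\qquad I_\nu(\delta)=\sum_{i,a}\frac{\delta_i(a)^2}{\nu_i(a)}\ge\norm\delta^2,
\]
where $I_\nu$ is the Fisher information of the family of product measures.

\begin{example}
For $\mathbb{Z}_2$ synchronisation $F$ is an even function of $m\in[-1,1]^n$. If it were strictly convex, its only stationary point would be $m=0$, which carries no information on $x$. For $\lambda>1$ we can therefore hope for curvature only locally.
\end{example}

The next result explains why $F$ is the right functional. It requires no condition on $\pi$ or $\lambda$, and is proved in Section~\ref{sec:proofTAP}.

\begin{prop}\label{prop:TAP}
For all $n$,
\[
\sum_{k=0}^{n-1}\E\,\KL\big(p^k_n\,\big|\,T_k(p^k)_n\big)\le C.
\]
\end{prop}

\subsection{Main assumption}

Our assumption concerns a scalar channel. Let $X\sim\pi$ and $Z\sim N(0,1)$ be independent. Then $\nu_\gamma=\pi_{\gamma,\gamma X+\sqrt\gamma Z}$ is the law of $X$ given $\gamma X+\sqrt\gamma Z$. Write $u_\gamma$ for its variance, and put
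\[
\mmse(\gamma)=\E u_\gamma,\qquad \mathsf H(\gamma)=-\E\log\nu_\gamma(X),\qquad \mathsf B(\gamma)=\E\norm{\delta_X-\nu_\gamma}^2.
\]
These functions are continuous, with $\mmse'(\gamma)=-\E u_\gamma^2$ and $\mathsf H'=-\mmse/2$ \cite{GWSV}. When a fraction $s$ of the signal is revealed, the effective signal-to-noise ratio of the other coordinates should solve
\begin{equation}\label{eq:fixed}
\gamma=\lambda^2\big(1-(1-s)\mmse(\gamma)\big).
\end{equation}
Equivalently, $\varsigma(\gamma)=s$, where for $0\le\gamma\le\lambda^2$
\begin{equation}\label{eq:varsigma}
\varsigma(\gamma)=1-\frac{1-\gamma/\lambda^2}{\mmse(\gamma)},\qquad
\varsigma'(\gamma)=\frac{1-\lambda^2(1-\varsigma(\gamma))\E u_\gamma^2}{\lambda^2\mmse(\gamma)}.
\end{equation}
Note that $\varsigma(\lambda^2)=1$, and that $\varsigma(0)\le0$ with equality exactly when $\E X=0$.

\begin{myassumption}[no first-order transition]\label{assu}
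There is $\gamma_0\in[0,\lambda^2)$ such that $\varsigma<0$ on $(0,\gamma_0)$, $\varsigma(\gamma_0)=0$ and $\varsigma'>0$ on $[\gamma_0,\lambda^2]$. If $\E X=0$, then $\lambda\ne1$.
\end{myassumption}

Under this assumption \eqref{eq:fixed} has a unique solution $\gamma_s$ for each $s\in(0,1]$, and $s\mapsto\gamma_s$ is continuously differentiable on $[0,1]$. By \eqref{eq:varsigma} and compactness,
\begin{equation}\label{eq:margin}
\kappa:=\min_{0\le s\le1}\big(1-\lambda^2(1-s)\E u_{\gamma_s}^2\big)>0.
\end{equation}
If $\E X=0$ and $\gamma_0>0$, then $\varsigma'(0)=\lambda^{-2}-1\le0$, so that $\lambda>1$. The non-rigorous analysis in \cite{GDKZ} predicts that sequential sampling breaks down at first-order transitions along the path $s\in[0,1]$. We do not prove a converse of this kind.

\subsection{Convex approximation of the free energy}

The regions of curvature are located by AMP. For $s\in[0,1)$ let $\gamma_{s,0}=0$, $h^0=0$, $m^{-1}=0$, and for $t\ge0$ define
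\begin{equation}\label{eq:AMP}
\begin{gathered}
\nu^{s,t}_i=\begin{cases}\delta_{x_i},&i\le\lfloor sn\rfloor,\\ \pi_{\gamma_{s,t},h^t_i},&i>\lfloor sn\rfloor,\end{cases}
\qquad m^t=m(\nu^{s,t}),\qquad b_t=(1-s)\mmse(\gamma_{s,t}),\\
h^{t+1}=\lambda Ym^t-\lambda^2b_tm^{t-1},\qquad \gamma_{s,t+1}=\lambda^2(1-b_t).
\end{gathered}
\end{equation}

\begin{prop}[local curvature]\label{prop:curv}
Under Assumption~\ref{assu} there exist $\eta>0$ and $c_{\min}\in(0,1)$ with the following property. For every $s\in(0,1)$ and every sufficiently large fixed $t$, with probability tending to one,
\begin{equation}\label{eq:curv}
\nabla^2F(\nu)[\delta,\delta]\ge c_{\min}I_\nu(\delta)\quad\text{for all $\delta$ tangent at $\nu$}
\end{equation}
holds simultaneously for all $\nu\in\Delta^n$ with $\norm{\nu-\nu^{s,t}}\le\eta\sqrt n$.
\end{prop}

The proof is in Section~\ref{sec:proofCurv}. It is important that $\eta$ does not depend on $s$ or $t$.

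For integers $J\ge2$ and $K\ge1$ put $k_0=K$ and $k_j=\lfloor jn/J\rfloor$ for $1\le j\le J$. We always take $K<k_1$. On the block $k_j\le k<k_{j+1}$ we use an $\F_{k_j}$-measurable centre $\bar\nu^j$. For $1\le j<J$ this is $\bar\nu^j=\nu^{j/J,t}$. For $j=0$ we first compute two candidates $\bar\nu^\pm$ from $Y$ alone:
\begin{itemize}
\item if $\gamma_0=0$, both equal $(\pi,\dots,\pi)$;
\item if $\E X\ne0$, both equal $\nu^{0,t}$;
\item otherwise $\lambda>1$, and they are the outputs of $t$ steps of the spectrally initialised AMP of \cite{MV}, one for each sign of the leading eigenvector (see Section~\ref{sec:SE}).
\end{itemize}
Then $\bar\nu^0$ is the candidate with the smaller value of $\sum_{i\le K}\norm{\delta_{x_i}-\bar\nu_i^\pm}^2$, or their average in case of a tie. Set $r_n=\eta\sqrt n/4$.

\begin{prop}[contraction]\label{prop:contr}
Under Assumption~\ref{assu} there is $J$ such that for every sufficiently large fixed $t$ the following holds. There is a sequence $\varepsilon_n\to0$, not depending on $K$, such that with probability at least $1-Ce^{-K/C}-\varepsilon_n$,
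\[
\norm{p^k-\bar\nu^j}\le r_n\qquad\text{for all }0\le j<J\text{ and }k_j\le k\le k_{j+1}.
\]
\end{prop}

This is proved in Section~\ref{sec:proofContr}. From now on fix $J$, and fix $t$ so large that Proposition~\ref{prop:contr} applies and Proposition~\ref{prop:curv} applies to $s=1/J,\dots,(J-1)/J$. For $k_j\le k<k_{j+1}$ let $\mathcal E_k\in\F_k$ be the event that
\[
\norm Y_{\op}\le\lambda B^2+3,\qquad\norm{p^k-\bar\nu^j}\le r_n,\qquad\text{\eqref{eq:curv} holds whenever }\norm{\nu-\bar\nu^j}\le2r_n.
\]
On the event of Proposition~\ref{prop:contr}, both $\bar\nu^0$ and $\bar\nu^1$ are within $r_n$ of $p^{k_1}$. The ball of radius $2r_n$ around $\bar\nu^0$ is then contained in the ball of radius $\eta\sqrt n$ around $\bar\nu^1$. The two propositions therefore give, with a new sequence $\varepsilon_n\to0$,
\begin{equation}\label{eq:good}
\P\Big(\bigcap_{k=K}^{n-1}\mathcal E_k\Big)\ge1-Ce^{-K/C}-\varepsilon_n.
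\end{equation}

Following the construction in \cite{NW,Alt}, define for $k_j\le k<k_{j+1}$ the surrogate free energy
\[
\tilde F_k(\nu)=\sum_{i=1}^n\KL(\nu_i|\pi)+\tilde U_k(\nu),\qquad \tilde U_k(\nu)=U(\nu)+L\big(\norm{\nu-\bar\nu^j}-r_n\big)_+^2.
\]
Let $\tilde T_k$ be defined like $T_k$, with $\tilde U_k$ in place of $U$. We minimise $\tilde F_k$ over $\Delta_k$ by mirror descent. With $\vartheta=(1+3L)^{-1}$, the iterates $\nu^{(l)}\in\Delta_k$ are given for $i>k$ by
\begin{equation}\label{eq:MD}
\nu^{(0)}_i=\pi,\qquad\nu^{(l+1)}_i\propto\big(\nu_i^{(l)}\big)^{1-\vartheta}\big(\tilde T_k(\nu^{(l)})_i\big)^{\vartheta}.
\end{equation}

\begin{thm}\label{thm:surrogate}
There is a constant $C_0$ such that the following holds on $\mathcal E_k$.
\begin{enumerate}
\item[(i)] $\tilde T_k(p^k)=T_k(p^k)$, and $\nabla\tilde U_k$ is $3L$-Lipschitz on $\Delta^n$.
\item[(ii)] $c_{\min}I_\nu\le\nabla^2\tilde F_k(\nu)\le\vartheta^{-1}I_\nu$ in tangent directions, on all of $\Delta_k$.
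\item[(iii)] The unique minimiser $\hat\nu$ of $\tilde F_k$ on $\Delta_k$ satisfies $\norm{\nu^{(l_*)}-\hat\nu}\le1/n$ for $l_*=\lceil C_0\log n\rceil$.
\end{enumerate}
\end{thm}

The penalty is $C^{1,1}$, and on the sphere $\norm{\nu-\bar\nu^j}=r_n$ statement (ii) refers to one-sided derivatives.

\begin{proof}
The penalty and its gradient vanish where $\norm{\nu-\bar\nu^j}\le r_n$, in particular at $p^k$. Elsewhere its Hessian has the eigenvalues $2L$ and $2L(1-r_n/\norm{\nu-\bar\nu^j})$. This gives (i) and, as $I_\nu(\delta)\ge\norm\delta^2$, the upper bound in (ii). Within distance $2r_n$ of $\bar\nu^j$ the lower bound follows from \eqref{eq:curv}. Beyond that distance the Hessian of the penalty is at least $L$, so $\nabla^2\tilde U_k\ge0$ and $\nabla^2\tilde F_k\ge I_\nu$.

Write $D(\nu,\nu')=\sum_{i>k}\KL(\nu_i|\nu_i')$. The iterate $\nu^{(l+1)}$ minimises $\nu\mapsto\nabla\tilde F_k(\nu^{(l)})^\top\nu+\vartheta^{-1}D(\nu,\nu^{(l)})$. The two bounds in (ii) and the three-point identity for $D$ give, as in \cite{LFN},
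\[
0\le\tilde F_k(\nu^{(l+1)})-\tilde F_k(\hat\nu)\le(\vartheta^{-1}-c_{\min})D(\hat\nu,\nu^{(l)})-\vartheta^{-1}D(\hat\nu,\nu^{(l+1)}).
\]
Hence $D(\hat\nu,\nu^{(l)})\le(1-c_{\min}\vartheta)^lCn$, and (iii) follows from Pinsker's inequality.
\end{proof}

Our approximation of $p^k$ is
\[
q^k=\tilde T_k(\nu^{(l_*)}),\qquad K\le k<n.
\]
It is a deterministic function of $(Y,x_1,\dots,x_k)$, defined for all values of these arguments, and $q^k_i$ charges every point of $\A$ for $i>k$. To bound its error we use a substitute for the triangle inequality.

\begin{lem}\label{lem:triangle}
If $p,q\in\Delta$, $d\in\R^{\A}$ and $q'\propto qe^d$, then $\KL(p|q')\le2\KL(p|q)+(\osc d)^2/4$.
\end{lem}

\begin{proof}
We have $\KL(p|q')=\KL(p|q)-p^\top d+\log q^\top e^d$. Hoeffding's lemma gives $\log q^\top e^d\le q^\top d+(\osc d)^2/8$. By Pinsker's inequality,
\[
(q-p)^\top d\le(\KL(p|q)/2)^{1/2}\osc d\le\KL(p|q)+(\osc d)^2/8.\qedhere
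\]
\end{proof}

\begin{thm}\label{thm:approx}
Under Assumption~\ref{assu}, uniformly in $n$ and $K$,
\[
\sum_{k=K}^{n-1}\E\big[\mathbf 1_{\mathcal E_k}\KL(p^k_{k+1}|q^k_{k+1})\big]\le C.
\]
\end{thm}

\begin{proof}
Work on $\mathcal E_k$, and write $p=p^k$ and $p'=T_k(p)=\tilde T_k(p)$. The gradient of the entropy is unbounded at the boundary of the simplex, so $\hat\nu$ is a stationary point in the relative interior of $\Delta_k$. By the definition of $p'$, the derivative of $\tilde F_k$ at $p'$ along $\Delta_k$ is given by $\nabla\tilde U_k(p')-\nabla\tilde U_k(p)$. Theorem~\ref{thm:surrogate} therefore yields
\[
c_{\min}\norm{p'-\hat\nu}^2\le\big(\nabla\tilde U_k(p')-\nabla\tilde U_k(p)\big)^\top(p'-\hat\nu)\le3L\norm{p'-p}\,\norm{p'-\hat\nu}.
\]
Here global convexity is used: $p'$ need not lie in the region of curvature of $F$. It follows that $\norm{\nu^{(l_*)}-p}\le C\norm{p-p'}+1/n$.

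For $i>k$ we have $q^k_i\propto p'_ie^{d_i}$, where $d=\nabla\tilde U_k(p)-\nabla\tilde U_k(\nu^{(l_*)})$, and
\[
\sum_i(\osc d_i)^2\le2\norm d^2\le18L^2\norm{\nu^{(l_*)}-p}^2.
\]
Lemma~\ref{lem:triangle} and Pinsker's inequality give
\[
\mathbf 1_{\mathcal E_k}\sum_{i>k}\KL(p_i|q_i^k)\le C\sum_{i>k}\KL(p_i|p'_i)+Cn^{-2}.
\]
Permuting the indices $k+1,\dots,n$ preserves $\P$ and the event $\mathcal E_k$, and permutes the components of $p$, $p'$ and $q^k$. On each side of the last display the $n-k$ summands thus have equal expectations. Divide by $n-k$, sum over $k$ and apply Proposition~\ref{prop:TAP}.
\end{proof}

\subsection{Sampling guarantees}

The sampler takes $Y$ and an integer $N\ge3$ as input. Set $K=\lceil\sqrt{\log N}\rceil$, and put $q^k_{k+1}=\pi$ for $k<K$. A \emph{proposal} $\sigma$ is generated by drawing $\sigma_{k+1}$ from $q^k_{k+1}$ for $k=0,\dots,n-1$, where $q^k$ is evaluated with $\sigma_1,\dots,\sigma_k$ in place of $x_1,\dots,x_k$. Its probability
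\[
q(\sigma|Y)=\prod_{k=0}^{n-1}q^k_{k+1}(\sigma_{k+1})
\]
is obtained along the way. The algorithm draws $N$ independent proposals, and returns one of them with probability proportional to $f_Y(\sigma)/q(\sigma|Y)$. Denote the law of the output by $\hat\Pi_N(\cdot|Y)$.

\begin{thm}\label{thm:main}
Under Assumption~\ref{assu} there are a constant $C$ and a sequence $\varepsilon_n\to0$ such that, for all large $n$ and all $3\le N\le e^n$, the sampler uses at most $CNn^3\log n$ operations and
\[
\E\,\big\|\hat\Pi_N(\cdot|Y)-\Pi(\cdot|Y)\big\|_{\mathrm{TV}}\le\frac{C}{\sqrt{\log N}}+\varepsilon_n.
\]
In particular, for $N=\lceil\log n\rceil$ the cost is $O(n^3\log^2n)$ and the error tends to zero.
\end{thm}

\begin{proof}
The centres cost $O(n^3)$ operations, and each iteration of \eqref{eq:MD} costs $O(n^2)$. A proposal and its weight therefore cost $O(n^3\log n)$. For large $n$ we have $K<k_1$.

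\emph{Step 1.} Let $D(\sigma)=\Pi(\sigma|Y)/q(\sigma|Y)$. As in \cite{CD}, the error of resampling is governed by the upper tail of $D$ under the target. For independent proposals $\sigma^2,\dots,\sigma^N$, each $D(\sigma^j)$ has mean one given $Y$. By symmetry and Jensen's inequality,
\[
\hat\Pi_N(\sigma|Y)=\Pi(\sigma|Y)\,\E\Big[\frac{N}{D(\sigma)+\sum_{j\ge2}D(\sigma^j)}\,\Big|\,Y\Big]\ge\Pi(\sigma|Y)\frac{N}{D(\sigma)+N-1}.
\]
The last ratio is at least $1-N^{-1/2}$ when $D(\sigma)\le\sqrt N$. Since $x$ has law $\Pi(\cdot|Y)$ given $Y$, we obtain
\begin{equation}\label{eq:SIR}
\E\,\big\|\hat\Pi_N(\cdot|Y)-\Pi(\cdot|Y)\big\|_{\mathrm{TV}}\le N^{-1/2}+\P\big(D(x)>\sqrt N\big).
\end{equation}

\emph{Step 2.} For $k<K$ let $\mathcal E_k$ be the sure event, and put
\[
\Lambda=\sum_{k=0}^{n-1}\mathbf 1_{\mathcal E_k}\log\frac{p^k_{k+1}(x_{k+1})}{q^k_{k+1}(x_{k+1})}.
\]
By \eqref{eq:chain}, $\Lambda=\log D(x)$ on $\bigcap_k\mathcal E_k$. Since $\mathcal E_k\in\F_k$, successive conditioning gives $\E e^{-\Lambda}\le1$, and hence $\E\Lambda_-\le1$. Each of the first $K$ terms has expectation at most $\log(1/\min_a\pi(a))$. So Theorem~\ref{thm:approx} shows $\E\Lambda\le CK$, and therefore $\E\Lambda_+\le CK$. Markov's inequality and \eqref{eq:good} give
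\[
\P\big(D(x)>\sqrt N\big)\le\frac{CK}{\log N}+Ce^{-K/C}+\varepsilon_n.
\]
Insert this into \eqref{eq:SIR} and recall the choice of $K$.
\end{proof}

\section{Applications}\label{sec:appl}

We verify Assumption~\ref{assu} through the following criterion.

\begin{lem}\label{lem:criterion}
Let $\lambda\ne1$. Suppose that for some $\gamma'\in[0,\lambda^2)$ we have $\varsigma<0$ on $(0,\gamma')$ and $\lambda^2\E u_\gamma^2<1$ on $[\gamma',\lambda^2]$. Then Assumption~\ref{assu} holds.
\end{lem}

\begin{proof}
We have $\varsigma(\gamma')\le0$ and $\varsigma(\lambda^2)=1$. Let $\gamma_0$ be the first zero of $\varsigma$ in $[\gamma',\lambda^2]$. By \eqref{eq:varsigma}, $\varsigma'>0$ at every point of this interval where $\varsigma\ge0$. Hence $\varsigma\ge0$ and $\varsigma'>0$ on $[\gamma_0,\lambda^2]$.
\end{proof}

\subsection{\texorpdfstring{$\mathbb{Z}_2$}{Z2} synchronisation}

\begin{cor}\label{cor:Z2}
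Let $\pi$ be uniform on $\{-1,1\}$. For every $\lambda>0$ with $\lambda\ne1$ there is an algorithm using $O(n^3\log^2n)$ operations whose output law is within total variation distance $o_\P(1)$ of $\Pi(\cdot|Y)$.
\end{cor}

\begin{proof}
Here $u_\gamma$ has the law of $\cosh^{-2}(\gamma+\sqrt\gamma Z)$. A Gaussian change of measure and symmetry give
\[
\E u_\gamma^2=e^{-\gamma/2}\,\E\cosh^{-3}(\sqrt\gamma Z),
\]
which decreases strictly from the value one. So $\psi=1-\mmse$ is strictly concave, with $\psi(0)=0$, $\psi'(0)=1$ and $\psi<1$ (cf.\ \cite{DAM}). If $\lambda<1$, apply Lemma~\ref{lem:criterion} with $\gamma'=0$. If $\lambda>1$, the equation $\lambda^2\psi(\gamma)=\gamma$ has a unique positive solution $\gamma'<\lambda^2$. By concavity, $\lambda^2\psi(\gamma)>\gamma$ on $(0,\gamma')$, which means $\varsigma<0$ there, and $\lambda^2\psi'<1$ on $[\gamma',\infty)$. Conclude by Lemma~\ref{lem:criterion} and Theorem~\ref{thm:main}.
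\end{proof}

\subsection{General priors}

\begin{cor}
For every finitely supported prior as in Section~\ref{sec:general} there is $\lambda_0<\infty$ such that Theorem~\ref{thm:main} applies whenever $\lambda<B^{-2}$ or $\lambda>\lambda_0$.
\end{cor}

\begin{proof}
Note that $u_\gamma\le B^2$ and $B\ge1$. For $\lambda<B^{-2}$ take $\gamma'=0$ in Lemma~\ref{lem:criterion}. For large $\lambda$ take $\gamma'=\lambda^2-1$. Comparison with the best linear estimator gives $\mmse(\gamma)\le(1+\gamma)^{-1}<1-\gamma/\lambda^2$ on $(0,\gamma')$, so $\varsigma<0$ there. Rounding the observation to the nearest point of $\A$ shows that $\mmse(\gamma)$ decays exponentially in $\gamma$. Hence $\lambda^2\E u_\gamma^2\le\lambda^2B^2\mmse(\lambda^2-1)<1$ for $\gamma\ge\gamma'$, once $\lambda$ is large.
\end{proof}

For intermediate $\lambda$, Assumption~\ref{assu} is a condition on one explicit function of one variable.

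\subsection{The Sherrington--Kirkpatrick model}

Let $\mu_\beta(\sigma)\propto\exp(\beta\sum_{i<j}W_{ij}\sigma_i\sigma_j)$ on $\{-1,1\}^n$, with $W$ as in \eqref{eq:model}. Sampling in normalised Wasserstein distance is possible for all $\beta<1$ \cite{EMS,Cel}. The total variation guarantees of which we are aware cover $\beta<1/2$ \cite{DLSS,Wang} and slightly beyond; see the discussion in \cite{GSZ}. This literature is developing quickly, and we record the next result as a by-product, using the planting argument of \cite{EMS}.

\begin{cor}
For every $0<\beta<1$ there is an algorithm using $O(n^3\log^2n)$ operations whose output law converges to $\mu_\beta$ in total variation, in probability over $W$.
\end{cor}

\begin{proof}
Take $\lambda=\beta$ in $\mathbb{Z}_2$ synchronisation. Then $\mu_\beta$ is the measure \eqref{eq:posterior} with $W$ in place of $Y$. The density of the law of $Y$ with respect to that of $W$ is the partition function of $\mu_\beta$ divided by its mean. By \cite{ALR}, for $\beta<1$ this ratio converges in distribution to a log-normal random variable. Le Cam's first lemma shows that the law of $W$ is contiguous to that of $Y$, so the claim follows from Corollary~\ref{cor:Z2}.
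\end{proof}

\section{Remaining proofs}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:TAP}}\label{sec:proofTAP}

For $0\le k\le n-1$ let $\G_k$ be generated by $(Y_{ij})_{i,j<n}$ and $x_1,\dots,x_k$. Put $z=(x_1,\dots,x_{n-1})$. We write $\gb{\cdot}$ for integration with respect to the law of $z$ given $\G_k$, and use superscripts $1,2$ for independent copies under this law. Define
\[
\mu=\frac{\gb z}{\sqrt n},\qquad y=\frac z{\sqrt n}-\mu,\qquad\bar u=\gb{\norm y^2},\qquad R=(y^1)^\top y^2,\qquad\chi_k=\gb{R^2}=\norm{\gb{yy^\top}}_{\mathrm F}^2.
\]
Then $\norm\mu\le B$, $\norm y\le2B$, $\gb y=0$ and $\gb R=0$.

\emph{Step 1: pinning.} We claim that
\begin{equation}\label{eq:pinning}
\sum_{k=0}^{n-1}\E\chi_k\le C.
\end{equation}
Indeed, $\chi_k=n^{-2}\sum_{i,j<n}\Cov(x_i,x_j|\G_k)^2$. The diagonal terms contribute at most $B^4/n$, and there are no other terms if $k\ge n-2$. For $k\le n-3$ let $H_k'=H(x_{k+1}|\G_k)$ be the conditional Shannon entropy. By exchangeability and Pinsker's inequality, the expected contribution of the off-diagonal terms is at most
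\[
\E\Cov(x_{k+1},x_{k+2}|\G_k)^2\le2B^4I(x_{k+1};x_{k+2}|\G_k)=2B^4(H'_k-H'_{k+1}),
\]
where $I$ denotes conditional mutual information. The sum telescopes and $H_0'\le\log|\A|$. This proves \eqref{eq:pinning}.

\emph{Step 2: the cavity law.} Fix $k$ and put $a_k^2=\E\chi_k+1/n$. The $\sigma$-field $\F_k$ is generated by $\G_k$ and $\xi=\sqrt n(Y_{nj})_{j<n}$. Given $\G_k$, the variable $x_n\sim\pi$ is independent of $z$, and $\xi$ equals $\lambda x_n(\mu+y)$ plus standard Gaussian noise. Let $\mathbf P$ be the law of $(x_n,\xi)$ given $\G_k$. Let $\mathbf Q$ be the law obtained when $y$ is replaced by zero. With $\theta=\lambda x_n$ and $\zeta=\xi-\theta\mu$,
\[
\frac{d\mathbf P}{d\mathbf Q}=\gb{E},\qquad E=\exp\big(\theta y^\top\zeta-\theta^2\norm y^2/2\big).
\]
Under $\mathbf Q$ the vector $\zeta$ is standard Gaussian and independent of $\theta$. Since $\gb R=0$ and $R$ is bounded,
\[
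\KL(\mathbf P|\mathbf Q)\le\E_{\mathbf Q}\gb E^2-1=\E_{\mathbf Q}\gb{e^{\theta^2R}}-1\le C\chi_k.
\]
The law of $x_n$ given $\xi$ is $p^k_n$ under $\mathbf P$, and is $\bar p=\pi_{\lambda^2\norm\mu^2,\,\lambda\xi^\top\mu}$ under $\mathbf Q$. The chain rule for relative entropy gives
\begin{equation}\label{eq:cavity}
\E\KL(p_n^k|\bar p)\le Ca_k^2.
\end{equation}

\emph{Step 3: the reaction term.} Given $(\G_k,x_n,\xi)$, the law of $y$ has density $E/\gb E$ with respect to $\gb\cdot$. Jensen's inequality gives the deterministic lower bound $\gb E\ge e^{-\theta^2\bar u/2}\ge1/C$. Hence, for a scalar or vector valued function $\phi$ of $(y,x_n,\xi)$,
\begin{equation}\label{eq:second}
\E\Big[\big\|\E[\phi|\F_k]\big\|^2\,\Big|\,\G_k\Big]\le\E_{\mathbf Q}\frac{\norm{\gb{\phi E}}^2}{\gb E}\le C\,\E_{\mathbf Q}\gb{(\phi^1)^\top\phi^2E^1E^2}.
\end{equation}
The weight $E^1E^2$ has $\mathbf Q$-mean $e^{\theta^2R}$ given $\theta$, and it shifts the mean of $\zeta$ to $\theta(y^1+y^2)$. For $\phi=y$ the right side of \eqref{eq:second} is thus $C\,\E_{\mathbf Q}\gb{Re^{\theta^2R}}\le C\chi_k$, and so
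\begin{equation}\label{eq:meanshift}
\E\big\|\E[y|\F_k]\big\|^2\le Ca_k^2.
\end{equation}
Next take $\phi=\xi^\top y-\theta\bar u$, and put $f=\norm y^2-\bar u+\mu^\top y$. This function is bounded and $\gb f=0$. After the shift, $\phi^1$ and $\phi^2$ are Gaussian with means $\theta(f^1+R)$ and $\theta(f^2+R)$, and with covariance $R$. Given $\theta$, the last expectation in \eqref{eq:second} therefore equals
\[
\Big\langle e^{\theta^2R}\big(R+\theta^2(f^1+R)(f^2+R)\big)\Big\rangle=\theta^4\norm{\gb{fy}}^2+O(\chi_k).
\]
Here we expanded to first order in $R$, and used that $\gb{f^1f^2}$, $\gb R$, $\gb{Rf^1}$ and $\gb{Rf^2}$ all vanish, while $\gb{Rf^1f^2}=\norm{\gb{fy}}^2$.

Now $f=\varrho-\mu^\top y$, where $\varrho=(\norm z^2-\gb{\norm z^2})/n$. We have $\norm{\gb{yy^\top}\mu}^2\le B^2\chi_k$, and
\[
\E\norm{\gb{\varrho y}}^2\le4B^2\Var(\norm z^2/n)\le C/n,
\]
because the coordinates of $z$ are independent under $\P$. So $\E\,\E[\phi|\F_k]^2\le Ca_k^2$. Let $m,Q,S$ be evaluated at $p^k$. Then $(Ym)_n=\xi^\top\mu+\E[\xi^\top y|\F_k]$ and $\E[\theta\bar u|\F_k]=\lambda\bar um_n$, and we have shown that
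\begin{equation}\label{eq:onsager}
\E\big((Ym)_n-\xi^\top\mu-\lambda\bar um_n\big)^2\le Ca_k^2.
\end{equation}

\emph{Step 4.} Since $Q=\norm{\mu+\E[y|\F_k]}^2+m_n^2/n$, it follows from \eqref{eq:meanshift} that $\E(Q-\norm\mu^2)^2\le Ca_k^2$. Both $S=\E[\norm x^2/n|\F_k]$ and $\bar u+\norm\mu^2=\gb{\norm z^2}/n$ are within $Cn^{-1/2}$ of one in $L^2(\P)$. Hence $\E(S-Q-\bar u)^2\le Ca_k^2$. By \eqref{eq:T} and \eqref{eq:onsager}, $T_k(p^k)_n\propto\bar pe^d$ with
\[
d(a)=(h_n-\lambda\xi^\top\mu)a-\lambda^2(Q-\norm\mu^2)a^2/2,\qquad\E(\osc d)^2\le Ca_k^2.
\]
Lemma~\ref{lem:triangle} and \eqref{eq:cavity} give $\E\KL(p^k_n|T_k(p^k)_n)\le Ca_k^2$. Sum over $k$ and use \eqref{eq:pinning}.\qed

\subsection{Some facts on message passing}\label{sec:SE}

Complete $W$ to a GOE matrix by adding independent diagonal entries $W_{ii}\sim N(0,2/n)$, and let $Y^\circ=\lambda xx^\top/n+W$. Then $\norm{Y-Y^\circ}_{\op}=o_\P(1)$. The iteration \eqref{eq:AMP} is built from bounded Lipschitz maps. For fixed $t$, replacing $Y$ by $Y^\circ$ thus changes $h^t$ and $\nu^{s,t}$ by $o_\P(\sqrt n)$.

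Let $s\in(0,1)$, or let $s=0$ and $\E X\ne0$. The right side of \eqref{eq:fixed} is then strictly increasing in $\gamma$ and positive at zero. So $\gamma_{s,t}$ increases strictly to the smallest fixed point, which is $\gamma_s$. Run \eqref{eq:AMP} with $Y^\circ$ and put
\begin{equation}\label{eq:g}
g^{l+1}=Wm^l-\lambda b_lm^{l-1},\qquad l\ge0.
\end{equation}
We use the state evolution theorem \cite{BM,JM,FVRS} in the following form. For fixed $t$ we have $\norm{h^t-\gamma_{s,t}x-\lambda g^t}=o_\P(\sqrt n)$, and the empirical law of $(x_i,\mathbf 1_{i\le sn},g_i^1,\dots,g_i^{t+1})_{i\le n}$ converges in probability, in the quadratic Wasserstein distance, to the law of $(X,\Omega,G^1,\dots,G^{t+1})$. Here $X\sim\pi$, $\Omega\sim\mathrm{Bernoulli}(s)$ and the centred Gaussian vector $G$ are independent, and
\[
\E G^{l+1}G^{l'+1}=\E M^lM^{l'}.
\]
The variable $M^l$ equals $X$ if $\Omega=1$. Otherwise it is the mean of $\pi_{\gamma_{s,l},H^l}$, where $H^0=0$ and $H^l=\gamma_{s,l}X+\lambda G^l$.

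It follows by induction that
\begin{equation}\label{eq:gram}
\E M^lM^{l'}=1-b_{\min(l,l')}.
\end{equation}
Indeed, if this holds for $l,l'<t$, then $(H^l)_{l\le t}$ is a Brownian motion with drift $X$ observed at the times $\gamma_{s,l}$. So $(M^l)_{l\le t}$ is the martingale of posterior means of $X$, and $\E(M^l)^2=1-b_l$. Since $1-b_l$ is positive and strictly increasing, the Gram matrix \eqref{eq:gram} is invertible.

For $\lambda>1$ we also use the state evolution theorem for Bayes-optimal AMP with spectral initialisation \cite{MV}. Start that iteration from the leading eigenvector of $Y^\circ$, signed to have non-negative inner product with $x$. Its iterates $\hat h^t$ are built from Lipschitz maps, and the empirical law of $(x_i,\hat h_i^t)$ converges to that of $(X,\hat\gamma_tX+\sqrt{\hat\gamma_t}Z)$, where
\[
\hat\gamma_0=\lambda^2-1,\qquad\hat\gamma_{t+1}=\lambda^2(1-\mmse(\hat\gamma_t)).
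\]
The leading eigenvalue is separated from the rest of the spectrum, so the same is true for $Y$. The candidates in Section~\ref{sec:general} are $\bar\nu_i^\pm=\pi_{\hat\gamma_t,\hat h_i^t}$, for the two signs of the eigenvector. Under Assumption~\ref{assu}, $\gamma_0$ is the only positive fixed point of this monotone recursion, and $\hat\gamma_t\to\gamma_0$.

\subsection{Proof of Proposition~\ref{prop:curv}}\label{sec:proofCurv}

Fix $s\in(0,1)$ and $t\ge1$, and write $\nu^t=\nu^{s,t}$ and $\av(\cdot)=n^{-1}\sum_i(\cdot)_i$.

\emph{Step 1: reduction.} It suffices to find $\eta,c_1>0$, independent of $s$ and $t$, such that for large $t$, with probability tending to one,
\begin{equation}\label{eq:goal}
\nabla^2F(\nu)[\delta,\delta]\ge c_1\norm v^2
\end{equation}
on the ball in question. Indeed, \eqref{eq:hess} and $\norm w\le C\norm\delta$ give $\nabla^2F(\nu)[\delta,\delta]\ge I_\nu(\delta)/2-C\norm v^2$ when $\norm Y_{\op}\le\lambda B^2+3$. A convex combination of the two bounds yields \eqref{eq:curv}.

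By Section~\ref{sec:SE} we may replace $Y$ by $Y^\circ$, both in $F$ and in \eqref{eq:AMP}, if we double the radius and slightly increase $c_1$. The case $v=0$ is trivial. By homogeneity we need to bound $\mathcal H=n^{-1}\nabla^2F(\nu)[\delta,\delta]$ from below on
\[
\mathcal S=\big\{(\nu,\delta):\norm{\nu-\nu^t}\le2\eta\sqrt n,\ \delta\text{ tangent at }\nu,\ \norm v^2=n\big\}.
\]

\emph{Step 2: conditioning and Gaussian comparison.} Let $\mathbf M$, $\mathbf M_-$ and $\mathbf G$ be the matrices with columns $m^l$, $m^{l-1}$ and $g^{l+1}$, for $0\le l\le t$. Let $\mathbf B=\operatorname{diag}(b_0,\dots,b_t)$. By \eqref{eq:g}, $W\mathbf M=\mathbf G+\lambda\mathbf M_-\mathbf B$. Decompose $v=\mathbf M\alpha+v_\perp$ with $\mathbf M^\top v_\perp=0$. By \eqref{eq:gram}, the coefficients $\alpha$ are bounded on $\mathcal S$ by a constant depending on $s$ and $t$, with probability tending to one. Since $\mathbf M_-^\top v_\perp=0$,
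\[
v^\top Wv=v_\perp^\top Wv_\perp+2v^\top\mathbf G\alpha+\alpha^\top\big(\lambda\mathbf M^\top\mathbf M_-\mathbf B-\mathbf M^\top\mathbf G\big)\alpha.
\]
The derivative in $h$ of the mean of $\pi_{\gamma,h}$ is its variance. Gaussian integration by parts therefore gives $\E M^lG^{l'+1}=\lambda b_l\E M^{l-1}M^{l'}$, with $M^{-1}=0$. So $\mathbf M^\top\mathbf G$ equals the transpose of $\lambda\mathbf M^\top\mathbf M_-\mathbf B$ up to $o_\P(n)$, and uniformly on $\mathcal S$,
\begin{equation}\label{eq:split}
v^\top Wv=v_\perp^\top Wv_\perp+2v^\top\mathbf G\alpha+o_\P(n).
\end{equation}

Each $m^{l+1}$ is a function of $x$ and $Wm^0,\dots,Wm^l$. Given $\G=\sigma(x,W\mathbf M)$, the compression of $W$ to the orthogonal complement of the columns of $\mathbf M$ is therefore distributed as that of an independent GOE matrix \cite{Bol,BM}. We can write $\mathcal H=\mathcal H_0-\lambda v_\perp^\top Wv_\perp/n$, where $\mathcal H_0$ and $\mathcal S$ are $\G$-measurable. Let $\xi\sim N(0,I_n)$ be independent of everything else, and put
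\[
\mathcal H'=\mathcal H_0-2\lambda n^{-3/2}\norm{v_\perp}\,\xi^\top v_\perp.
\]
For any vectors $a,a'\in\R^n$,
\[
2\big\|\norm aa-\norm{a'}a'\big\|^2-\norm{aa^\top-a'a'^\top}_{\mathrm F}^2=\big(\norm a^2-\norm{a'}^2\big)^2+2\big(\norm a\norm{a'}-a^\top a'\big)^2\ge0.
\]
Thus, given $\G$, the processes $\mathcal H$ and $\mathcal H'$ have the same mean, and the increments of $\mathcal H'$ have the larger variance. The Sudakov--Fernique inequality gives $\E[\inf_{\mathcal S}\mathcal H|\G]\ge\E[\inf_{\mathcal S}\mathcal H'|\G]$. Both infima are $Cn^{-1/2}$-Lipschitz functions of standard Gaussian vectors, so they have conditional variance $O(1/n)$. It is therefore enough to show that $\inf_{\mathcal S}\mathcal H'$ exceeds a positive constant with probability tending to one.

\emph{Step 3: completing the square.} Let $m_i$ and $u_i$ be the mean and variance of $\nu_i$, and put
\[
z=\mathbf G\alpha+\frac{\norm{v_\perp}}{\sqrt n}\xi,\qquad\rho=\av(mv),\qquad\tau=\av(xv).
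\]
Then $|\rho|,|\tau|\le B$ and $S-Q=\av(u)$. Moreover $\xi^\top\mathbf M\alpha=o_\P(n)$ uniformly on $\mathcal S$. By \eqref{eq:hess} and \eqref{eq:split},
\[
\mathcal H'=\frac{I_\nu(\delta)}n-2\lambda\av(vz)+\lambda^2\big(\av(u)-\tau^2+2\rho\av(w)-2\rho^2\big)+o_\P(1).
\]
Introduce the functions
\[
\varphi_i(a)=\ell_i(a-m_i)-\lambda^2\rho(a-m_i)^2,\qquad\ell_i=\lambda z_i+\lambda^2\tau(x_i-m_i),
\]
and the tangent direction $\delta_i^0(a)=\nu_i(a)(\varphi_i(a)-\nu_i^\top\varphi_i)$. Expanding the square,
\[
I_\nu(\delta)=I_\nu(\delta-\delta^0)+2\sum_i\delta_i^\top\varphi_i-\sum_i\Var_{\nu_i}\varphi_i,
\]
and
\[
\frac1n\sum_i\delta_i^\top\varphi_i=\lambda\av(vz)+\lambda^2\big(\tau^2-\tau\rho-\rho\av(w)+2\rho^2\big).
\]
With $\Gamma=\rho^2+(\tau-\rho)^2$ we arrive at
\begin{equation}\label{eq:square}
\mathcal H'=\frac{I_\nu(\delta-\delta^0)}n+\lambda^2\big(\av(u)+\Gamma\big)-\av(\Var_\nu\varphi)+o_\P(1).
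\end{equation}
In terms of the third and fourth cumulants $c_{3,i}$ and $c_{4,i}$ of $\nu_i$,
\begin{equation}\label{eq:var}
\begin{gathered}
\Var_{\nu_i}\varphi_i=\ell_i^2u_i-2\lambda^2\rho\,\ell_ic_{3,i}+\lambda^4\rho^2(c_{4,i}+2u_i^2),\\
v_i^0:=\sum_aa\delta^0_i(a)=\ell_iu_i-\lambda^2\rho\,c_{3,i}.
\end{gathered}
\end{equation}

\emph{Step 4: evaluating the averages.} We write $\mathrm{err}$ for quantities that are bounded, uniformly on $\mathcal S$, by $\omega(\eta)+C(b_{t-1}-b_t)^{1/2}+o_\P(1)$. Here $\omega(\eta)\to0$ as $\eta\to0$, and $\omega$ does not depend on $s$ or $t$.

The vector $z$ is a linear combination of $g^1,\dots,g^{t+1},\xi$ with bounded coefficients. So state evolution applies to it uniformly on $\mathcal S$. It shows that $z$ is asymptotically described by a centred Gaussian variable $\mathsf Z$, independent of $(X,\Omega)$ and jointly Gaussian with $G^t$, such that
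\begin{align*}
\E\mathsf Z^2&=\frac{\norm{\mathbf M\alpha}^2+\norm{v_\perp}^2}n+o_\P(1)=1+o_\P(1),\\
\E\mathsf ZG^t&=\av(m^{t-1}v)+o_\P(1)=\rho+\mathrm{err}.
\end{align*}
The last equality uses $\norm{m-m^t}\le C\eta\sqrt n$ and $\norm{m^t-m^{t-1}}^2/n\to b_{t-1}-b_t$. Splitting according to whether $|z_i|\le\eta^{-1/4}$ gives
\[
\frac1n\sum_i(1+z_i^2)\norm{\nu_i-\nu_i^t}=\mathrm{err}.
\]
In averages of polynomials in $(\nu_i,x_i)$, multiplied by $1$, $z_i$ or $z_i^2$, we may therefore replace $\nu$ by $\nu^t$ and pass to the limit.

Let $M,u,c_3,c_4$ denote the first four cumulants of the limit of $\nu^t_i$. If $\Omega=1$, then $M=X$ and the others vanish. If $\Omega=0$, they are functions of $H^t$, and each is the derivative of the preceding one. For a smooth function $\psi$ of $(H^t,X,\Omega)$ with bounded derivatives, Gaussian integration by parts gives
\[
\E\mathsf Z\psi=\lambda\rho\,\E\partial_h\psi+\mathrm{err},\qquad\E\mathsf Z^2\psi=\E\psi+\lambda^2\rho^2\,\E\partial_h^2\psi+\mathrm{err}.
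\]
As the limit of $\nu_i^t$ is the conditional law of $X$, we also have $\E(X-M)c_3=0$ and $\E(X-M)^2u=\E u^2$. Consequently,
\begin{align*}
\av(\ell^2u)&=\lambda^2\E u+\lambda^4\big(\rho^2\E c_4-2\rho\tau\E u^2+\tau^2\E u^2\big)+\mathrm{err},\\
\av(\ell c_3)&=\lambda^2\rho\,\E c_4+\mathrm{err}.
\end{align*}
The fourth cumulants cancel in \eqref{eq:var}, leaving $\av(\Var_\nu\varphi)=\lambda^2\E u+\lambda^4\Gamma\,\E u^2+\mathrm{err}$.

Now $\E u^2=(1-s)\E u_{\gamma_{s,t}}^2$. By \eqref{eq:margin}, $\lambda^2\E u^2\le1-\kappa/2$ for large $t$. The Cauchy--Schwarz inequality gives $\norm{v-v^0}^2\le B^2I_\nu(\delta-\delta^0)$. So \eqref{eq:square} yields
\begin{equation}\label{eq:lower}
\mathcal H'\ge\frac{\norm{v-v^0}^2}{B^2n}+\frac{\lambda^2\kappa}2\,\Gamma-|\mathrm{err}|.
\end{equation}
The first two terms on the right cannot both be small. Indeed, $\av(z^2u^2)\le\E u^2+C\rho^2+|\mathrm{err}|$ and $|\rho|+|\tau|\le C\sqrt\Gamma$. By \eqref{eq:var},
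\[
1=\frac{\norm v}{\sqrt n}\le\frac{\norm{v-v^0}}{\sqrt n}+\sqrt{1-\kappa/2}+C\sqrt\Gamma+C|\mathrm{err}|^{1/2}.
\]
Once $|\mathrm{err}|$ is below a constant depending only on $\pi$ and $\lambda$, the right side of \eqref{eq:lower} is therefore bounded below by a positive constant of the same kind. Choose first $\eta$ small, independently of $s$, and then $t$ large. This proves \eqref{eq:goal}.\qed

\subsection{Proof of Proposition~\ref{prop:contr}}\label{sec:proofContr}

Put $\mathcal R(s)=(1-s)\mathsf B(\gamma_s)$, a continuous function on $[0,1]$. We first identify it as the Bayes risk, by an area argument of the kind used in \cite{DAM}.

\begin{lem}\label{lem:risk}
Under Assumption~\ref{assu}, $\norm{e-p^{\lfloor sn\rfloor}}^2/n\to\mathcal R(s)$ in probability for every $s\in(0,1]$.
\end{lem}

\begin{proof}
The case $s=1$ is trivial. Let $H_k=H(x_{k+1}|\F_k)$, which is non-increasing in $k$ by exchangeability. Let $s\in(0,1)$ and $k=\lfloor sn\rfloor$. The loss $-\log\nu_i^{s,t}(x_i)$ is a Lipschitz function of $h_i^t$, and $\E\norm{h^t}^2\le C_tn$. So state evolution and uniform integrability give
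\begin{equation}\label{eq:excess}
0\le\frac1{n-k}\sum_{i>k}\E\KL(p_i^k|\nu_i^{s,t})=\mathsf H(\gamma_{s,t})-H_k+o(1).
\end{equation}
Letting $t\to\infty$, we find $\limsup_nH_{\lfloor sn\rfloor}\le\mathsf H(\gamma_s)$.

For the converse we use the replica-symmetric bound on the mutual information \cite{KXZ,LM}: for every $\gamma\ge0$,
\[
\limsup_{n\to\infty}\frac1nI(x;Y)\le\frac{(\lambda^2-\gamma)^2}{4\lambda^2}+I(X;\sqrt\gamma X+Z).
\]
With $\Psi(s,\gamma)=(1-s)\mathsf H(\gamma)-(\lambda^2-\gamma)^2/(4\lambda^2)$, this gives $\liminf_nH(x|Y)/n\ge\Psi(0,\gamma_0)$. By \eqref{eq:fixed}, $\partial_\gamma\Psi(s,\gamma_s)=0$. So the derivative of $s\mapsto\Psi(s,\gamma_s)$ is $-\mathsf H(\gamma_s)$, while $\Psi(1,\gamma_1)=0$. The chain rule for entropy now shows
\[
\liminf_{n\to\infty}\int_0^1H_{\lfloor sn\rfloor}\,ds\ge\Psi(0,\gamma_0)=\int_0^1\mathsf H(\gamma_s)\,ds.
\]
Together with the pointwise upper bound and boundedness, this gives convergence of $s\mapsto H_{\lfloor sn\rfloor}$ to $\mathsf H(\gamma_s)$ in $L^1(0,1)$. These functions are monotone and the limit is continuous, so they converge at every $s\in(0,1)$. By \eqref{eq:excess} and Pinsker's inequality,
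\[
\limsup_{n\to\infty}\frac1n\E\norm{p^{\lfloor sn\rfloor}-\nu^{s,t}}^2\le2\big(\mathsf H(\gamma_{s,t})-\mathsf H(\gamma_s)\big).
\]
State evolution also gives $\norm{e-\nu^{s,t}}^2/n\to(1-s)\mathsf B(\gamma_{s,t})$ in probability. Let $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contr}]
Put $\epsilon=\eta^2/200$. Choose $J\ge2$ such that $|\mathcal R(s)-\mathcal R(s')|\le\epsilon$ whenever $|s-s'|\le1/J$. By Section~\ref{sec:SE}, for all large $t$ and with probability tending to one,
\[
\frac{\norm{e-\bar\nu^j}^2}n\le\mathcal R(j/J)+\epsilon\quad(1\le j<J),\qquad\min_\pm\frac{\norm{e-\bar\nu^\pm}^2}n\le\mathcal R(0)+\epsilon.
\]
In the spectral case, label the two candidates by the sign of the inner product of the eigenvector with $x$. The losses $\norm{\delta_{x_i}-\bar\nu_i^\pm}^2\in[0,2]$ are then exchangeable in $i$. By Hoeffding's inequality for sampling without replacement, their averages over $i\le K$ are within $\epsilon/2$ of their averages over $i\le n$, except with probability $4e^{-K/C}$. In that case $\norm{e-\bar\nu^0}^2/n\le\mathcal R(0)+2\epsilon$. For a tie this follows from convexity.

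For $0\le j<J$ define
\[
V_j=\frac1n\big(\norm{e-\bar\nu^j}^2-\norm{e-p^{k_{j+1}}}^2\big)\le2,\qquad A_j=\{V_j>4\epsilon\}.
\]
By the preceding bounds and Lemma~\ref{lem:risk}, $\P(A_j)\le4e^{-K/C}+o(1)$, where the $o(1)$ term does not depend on $K$.

Let $k_j\le k\le k_{j+1}$. The centre $\bar\nu^j$ is $\F_k$-measurable and $(p^k)_k$ is a martingale with terminal value $e$. Therefore
\[
\frac{\norm{p^k-\bar\nu^j}^2}n\le\E\Big[\frac{\norm{p^{k_{j+1}}-\bar\nu^j}^2}n\,\Big|\,\F_k\Big]=\E[V_j|\F_k]\le4\epsilon+2\P(A_j|\F_k).
\]
By Doob's maximal inequality, $\max_k\P(A_j|\F_k)\le\epsilon$ except with probability $\P(A_j)/\epsilon$. Since $6\epsilon<\eta^2/16=r_n^2/n$, a union bound over the $J$ blocks completes the proof.
\end{proof}

\end{document}
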